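\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\cJ{\mathcal{J}}
\def\cF{\mathcal{F}}
\def\ind{\mathbf{1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Fisher--KPP approximation and asymptotic shape for the slightly supercritical contact process above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

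\begin{document}
\maketitle

\begin{abstract}
We consider the contact process on $\Z^d$, $d>4$, with a fixed and sufficiently spread-out dispersal kernel, when the birth rate exceeds its critical value by a small amount $\varepsilon$. We prove that the asymptotic shape of the population, divided by $\sqrt\varepsilon$, converges to a Euclidean ball, that the survival probability is equivalent to a constant times $\varepsilon$, and that the rescaled density converges to a solution of the Fisher--KPP equation. The radius of the ball and the constant are the front speed and the positive equilibrium of this equation. There is no stirring and the range does not grow, so the competition between relatives remains strong. We average it in a martingale problem, by means of test functions built on the reproductive value of a configuration, and we reach infinite times by confining lineages. The only model-specific input is the known behaviour of the two-point function at the critical point.
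\end{abstract}

\section{Introduction}

The invasion of space by a population with local competition is a basic question in ecology. Its usual macroscopic description is the Fisher--KPP equation
\begin{equation}\label{kpp}
\partial_t v=\frac{\sigma^2}{2}\Delta v+av-bv^2,
\end{equation}
whose solutions approach the equilibrium $a/b$ on a ball that grows at speed $c_*=\sigma\sqrt{2a}$. The simplest individual-based description is the contact process. Individuals live on $\Z^d$, die at rate $1$, and send offspring to nearby sites at rate $\lambda$. An offspring that lands on an occupied site is lost. Above a critical value $\lambda_c$, the family of one individual survives with probability $\theta(\lambda)>0$, and it then grows linearly with a deterministic asymptotic shape (see Durrett and Griffeath \cite{DG}, Bezuidenhout and Grimmett \cite{BG}). Neither the shape nor $\theta$ is explicit. The mean-field theory of directed percolation predicts that, for $d>4$, equation \eqref{kpp} becomes exact as $\varepsilon=\lambda-\lambda_c$ decreases to $0$, and in particular that the speed vanishes like $\sqrt\varepsilon$ (see the survey \cite{Hin}).

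In this paper we prove this prediction for the spread-out model in every dimension $d>4$. The kernel is fixed and only $\lambda$ varies. We construct positive constants $a$, $b$, and show that the density, measured in units of $\varepsilon$ on the space and time scales $\varepsilon^{-1/2}$ and $\varepsilon^{-1}$, follows \eqref{kpp} (Theorem \ref{th:kpp}). The equation also gives the right answer when time is sent to infinity first: $\theta(\lambda)\sim(a/b)\varepsilon$ (Theorem \ref{th:surv}), and the asymptotic shape is equivalent to the Euclidean ball of radius $c_*\sqrt\varepsilon$ (Theorem \ref{th:shape}).

\medskip\noindent
M\'el\'eard and Tran \cite{MT} also study populations without the branching property. They consider birth and death rates of order $n$ whose difference is of order one, obtain a superprocess from a martingale problem on a specially chosen class of test functions, and control the lineages by first-moment comparison with non-interacting particles. The contact process accelerated by $n=1/\varepsilon$ is in a similar regime, and we too use a martingale problem and first-moment bounds on lineages. The difference is that the competition now acts at rate $n$ as well. It cannot be treated as a bounded perturbation, and it changes every coefficient of the limit. Our test functions therefore weight the individuals by their contribution to the reproductive value $h$ of the configuration. The main new step is a Liouville property for $h$ (Proposition \ref{prop:liouville}), which allows us to average the competition.

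\medskip\noindent
Reaction-diffusion limits of particle systems are classical when rapid stirring is added, see De Masi, Ferrari and Lebowitz \cite{DFL} and Durrett and Neuhauser \cite{DN}. Durrett and Perkins \cite{DP} obtain a super-Brownian limit for the contact process when the range tends to infinity, and deduce survival by a comparison with oriented percolation, which we also use. For a fixed kernel and $\lambda>\lambda_c$, the results of Barsky and Wu \cite{BW} and Sakai \cite{Sak} show that $\theta(\lambda)/\varepsilon$ stays between two positive constants. To our knowledge, neither the convergence of this ratio nor a lower bound of the right order on the speed was available. Much more is known at $\lambda=\lambda_c$, through the lace expansion. Van der Hofstad and Sakai obtain the asymptotics of the two-point function \cite{HS04} and of the higher-point functions \cite{HS10}, and van der Hofstad and Holmes \cite{HH} that of the survival probability. Of these three results we only need the first. For unoriented critical percolation, limit theorems based on two-point estimates have recently been obtained by Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} and by Blanc-Renaudie and Hutchcroft \cite{BH}.

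\medskip\noindent
Section 2 describes the model and gives the moment estimates. The test functions are introduced in Section 3, where we prove the superprocess and Fisher--KPP approximations. Survival and shape are studied in Section 4. The Liouville property and a technical estimate are proved in the appendices.

\bigskip\noindent
\textbf{Notation:} Let $\cS$ be the set of finite subsets of $\Z^d$, and $Q_R=[-R,R]^d\cap\Z^d$. For $S\in\cS$, functions $\phi,g$ on $\Z^d$ and $F$ on $\cS$, we set
\[
\langle S,\phi\rangle=\sum_{x\in S}\phi(x),\qquad W_g(S)=\sum_{x,y\in S}g(x-y),\qquad \nabla_xF(S)=F(S\cup\{x\})-F(S).
\]
Note that $\nabla_x\nabla_x=-\nabla_x$. We write $\|\nabla F\|=\sup_{x,S}|\nabla_xF(S)|$, and $S_{<x}$ for the set of points of $S$ that precede $x$ in the lexicographical order. For $\varphi$ on $\R^d$, we put $\varphi^{(n)}(x)=\varphi(x/\sqrt n)$. The semigroup generated by $\frac{\sigma^2}2\Delta$ is $(p_t)$. Constants $C$ may change from line to line.

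\section{The contact process and its lineages}

\subsection{Lineages}

Let $D$ be a probability on $\Z^d\setminus\{0\}$ with $D(x)=D(-x)$, whose support is finite and generates $\Z^d$. Independent Poisson processes place death marks on each site at rate $1$, and arrows from $x$ to $y$ at rate $\lambda D(y-x)$. They generate a filtration $(\cF_t)$. A \textit{lineage} is a c\`adl\`ag path in $\Z^d$ that jumps only along arrows and meets no death mark. The population $\xi^S_t$ is the set of positions at time $t$ of the lineages that start from $S$ at time $0$. We write $\xi^x_t$ if $S=\{x\}$, and $\xi_t=\xi^0_t$. If only the lineages that stay in a given region are kept, we speak of the process \textit{confined} to that region.

The process is increasing in $\lambda$, additive and self-dual (see \cite{Lig}):
\begin{equation}\label{dual}
\xi^S_t=\bigcup_{x\in S}\xi^x_t,\qquad \P(\xi^S_t\cap S'\neq\emptyset)=\P(\xi^{S'}_t\cap S\ne\emptyset).
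\end{equation}

\subsection{Population dynamics}

For real $n\in[1,\infty]$, we take $\lambda=\lambda_n=\lambda_c+1/n$. We denote the law and the semigroup by $\P^n$ and $P^n_t$, and set
\[
\tau^n_t(x)=\P^n(x\in\xi_t),\qquad \theta^n_t=\P^n(\xi_t\ne\emptyset).
\]
The superscript is omitted in the critical case $n=\infty$. The function $\tau^n_t$ is even, and $\tau^n_{t+s}\le\tau^n_t*\tau^n_s$ by the Markov property and additivity. The generator is $\cL+\cJ/n$, where
\[
\cJ F(S)=\sum_{x\in S}\sum_yD(y-x)\nabla_yF(S),\qquad
\cL F(S)=\lambda_c\cJ F(S)-\sum_{x\in S}\nabla_xF(S\setminus x).
\]
Hence, if $\|\nabla F\|<\infty$,
\begin{equation}\label{duhamel}
P^n_tF=P_tF+\frac1n\int_0^tP^n_s\cJ P_{t-s}F\,ds.
\end{equation}

\noindent\textbf{Assumption (H):} We have $d>4$, and there are $A,\sigma,C\in(0,\infty)$ such that
\[
\lim_{t\to\infty}\sum_x\tau_t(x)e^{ik\cdot x/\sqrt t}=Ae^{-\sigma^2|k|^2/2}\quad(k\in\R^d),
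\]
\[
\sum_x|x|^2\tau_t(x)\le Ct,\qquad \|\tau_t\|_\infty\le Ct^{-d/2}\qquad(t\ge1).
\]

\begin{ex}\label{ex}
Let $d>4$ and let $D$ be uniform on $Q_L\setminus\{0\}$. By van der Hofstad and Sakai \cite[Theorem 1.1]{HS04}, there is $L_0(d)$ such that (H) holds for every $L\ge L_0(d)$. All our results are therefore unconditional for this model.\hfill$\Box$
\end{ex}

\noindent We assume (H) throughout, and make no other use of the size of the range. Submultiplicativity gives $A\le A^2$, so $A\ge1$. Since $\E|\xi_t|$ is bounded and $|\xi_t|\to\infty$ on survival, we have $\theta_t\to0$. The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{lem:tau}
Let $T,\kappa>0$. There is $C$ such that, for all $n\in[1,\infty]$ and all finite $t\le nT$,
\[
\sum_x\tau^n_t(x)e^{\kappa|x|/\sqrt{1+t}}\le C,\qquad \|\tau^n_t\|_\infty\le C(1+t)^{-d/2}.
\]
\end{lemma}

\noindent In particular $\|\tau^n_t*\tau^n_t\|_2\le C(1+t)^{-d/4}$, which is integrable in time because $d>4$. Thus
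\[
G=\int_0^\infty\tau_s*\tau_s\,ds\in\ell^2(\Z^d),
\]
and $G_R=G\ind_{Q_R^c}$ tends to $0$ in $\ell^2$ as $R\to\infty$. From $\tau_{t+s}(x+w)\ge\tau_t(x)\tau_s(w)$ and $\tau_s(0)\ge e^{-s}$, we also get
\begin{equation}\label{harnack}
\tau_t*\tau_t\le CG,\qquad G(\cdot+w)\le C_wG.
\end{equation}

\subsection{Martingale properties and moment estimates}

For $F,F'$ on $\cS$, let
\[
\Gamma^n(F,F')(S,S')=\sum_{x\in S\cap S'}\Big[\nabla_xF(S\setminus x)\nabla_xF'(S'\setminus x)+\lambda_n\sum_yD(y-x)\nabla_yF(S)\nabla_yF'(S')\Big],
\]
and $\Gamma F(S)=\Gamma^\infty(F,F)(S,S)$. We also set $\rho^{S,S'}_t(w)=\sum_z\P^n(z\in\xi^S_t,\ z+w\in\xi^{S'}_t)$.

\begin{prop}\label{prop:mom}
Let $T>0$, $n\in[1,\infty]$, let $t\le nT$ be finite, and let $\|\nabla F\|,\|\nabla F'\|<\infty$. The constants below may depend on $T$, but not on $n$, $t$ or $S$.\\
(i) We have $|\nabla_xP^n_tF|\le\sum_z\tau^n_t(z-x)\sup|\nabla_zF|$, and
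\begin{equation}\label{cov}
\Cov^n\big(F(\xi^S_t),F'(\xi^{S'}_t)\big)=\int_0^t\E^n\,\Gamma^n(P^n_{t-s}F,P^n_{t-s}F')(\xi^S_s,\xi^{S'}_s)\,ds.
\end{equation}
(ii) For the process itself, or confined to any region,
\begin{equation}\label{var}
\Var^nF(\xi^S_t)\le C\|\nabla F\|^2\,t\,|S|.
\end{equation}
(iii) For $g\ge0$,
\begin{equation}\label{energy}
\E^nW_g(\xi^S_t)\le C\|g\|_2\big(|S|+|S|^2(1+t)^{-d/4}\big).
\end{equation}
(iv) If $n=\infty$, then $\rho^{x,y}_t(w)\le C_wG(x-y)$ for all $x,y,w\in\Z^d$.
\end{prop}

\begin{proof}
The gradient bound follows from additivity. The processes $P^n_{t-s}F(\xi^S_s)$ and $P^n_{t-s}F'(\xi^{S'}_s)$, $s\le t$, are martingales. They are square integrable because the population is dominated by a Yule process. They can jump together only at a death mark on a common site, or at an arrow leaving a common site. Computing their bracket gives \eqref{cov}, and \eqref{var} follows. The same argument applies to a confined process, whose two-point function is at most $\tau^n$.

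Now apply (i) to the indicators of $\{z\in S\}$ and $\{z+w\in S\}$, and sum over $z$:
\begin{equation}\label{pair}
\rho^{S,S'}_t(w)\le\sum_{x\in S,\,y\in S'}\tau^n_t*\tau^n_t(w+x-y)+C\int_0^t\E^n|\xi^S_s\cap\xi^{S'}_s|\ \tau^n_{t-s}*\tau^n_{t-s}(w)\,ds.
\end{equation}
Taking $S'=S$ and using the Cauchy--Schwarz inequality in $w$ gives (iii). For $n=\infty$, \eqref{pair} and \eqref{harnack} give $\rho^{0,0}_t\le CG$. By duality and inclusion-exclusion, $\E|\xi^x_s\cap\xi^y_s|=\rho^{0,0}_s(x-y)\le CG(x-y)$. We insert this in \eqref{pair} and use \eqref{harnack} to get (iv).
\end{proof}

\subsection{Confinement of the lineages}

As in the compact containment argument of \cite{MT}, we bound the mean number of individuals with an exceptional past. Let $q^n_t(r)$ be the mean number of sites $x$ such that some lineage from $(0,0)$ to $(x,t)$ leaves the Euclidean ball of radius $r$.

\begin{lemma}\label{lem:conf}
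For every $T>0$, $\ \lim_{R\to\infty}\limsup_{n\to\infty}q^n_{nT}(R\sqrt n)=0$.
\end{lemma}

\begin{proof}
Let $K$ bound $\|\tau^n_t\|_1$ for $t\le nT$. Consider a lineage that leaves the ball of radius $r+r'$. Either it is at distance more than $r'$ from the origin at time $t/2$, or during one of the two halves of $[0,t]$ it moves by more than $r$ from its position at the start of that half. The two halves are independent, so
\[
q^n_t(r+r')\le 2Kq^n_{t/2}(r)+K\sum_{|x|>r'}\tau^n_{t/2}(x).
\]
Let $t_j=2^{-j}nT$, and let $k$ be such that $1\le t_k<2$. The mean number of chains of $i$ consecutive arrows from the origin before time $2$ is $(2\lambda_n)^i/i!$, so $q^n_{t_k}(\sqrt n)\le Ce^{-\sqrt n}$. Fix $\ell>0$ and iterate the inequality with $r'_j=\ell2^{j/4}\sqrt{t_j}$, $1\le j\le k$. These numbers add up to at most $6\ell\sqrt{nT}$. By Lemma \ref{lem:tau},
\[
q^n_{nT}\big(\sqrt n+6\ell\sqrt{nT}\big)\le C(2K)^ke^{-\sqrt n}+C\sum_{j\ge1}(2K)^je^{-\ell2^{j/4}}.
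\]
Since $k=O(\log n)$, we conclude by letting $n\to\infty$ and then $\ell\to\infty$.
\end{proof}

\section{The superprocess and Fisher--KPP limits}

The drift of $|\xi_{nt}|$ contains a competition term of order $n|\xi_{nt}|$, so the linear test functions do not give a closed martingale problem. We begin by replacing the number of individuals by a conserved quantity, the reproductive value. The two lemmas of this paragraph are proved in Appendix \ref{appA}.

\begin{lemma}\label{lem:h}
The limit $h(S)=A^{-1}\lim_{t\to\infty}\E|\xi^S_t|$ exists for $S\in\cS$. The function $h$ is translation invariant, $h(\emptyset)=0$, $h(\{0\})=1$ and $P_th=h$. Moreover $\nabla_xh(S)$ belongs to $[0,1]$ and is nonincreasing in $S$, and $|\nabla_x\nabla_yh|\le CG(x-y)$.
\end{lemma}

\noindent We share $h(S)$ among the individuals through the measure $\mu_S=\sum_{x\in S}\nabla_xh(S_{<x})\delta_x$. By telescoping and monotonicity,
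\begin{equation}\label{mu}
\mu_S(S)=h(S),\qquad \mu_S(B)\le h(B)\le|B|\quad\text{for }B\subset S.
\end{equation}

\begin{definition}
For bounded functions $f$ on $\cS$ and $\phi$ on $\Z^d$, we define the test function
\[
F_{f,\phi}(S)=\sum_{x\in S}\phi(x)f(S-x).
\]
We call $f$ \textit{local} if $f(S)$ depends only on $S\cap Q_r$ for some $r$. We call it \textit{quasi-local} if, for every $\eta>0$, there are a local $f'$ and $g\ge0$ with $\|g\|_2\le\eta$ such that $|f(S)-f'(S)|\le\sum_{y\in S}g(y)$.\hfill$\Box$
\end{definition}

\noindent After a long time, a test function feels the initial configuration only through $h$.

\begin{lemma}\label{lem:fact}
Let $f$ be local. The limit $c_f=A^{-1}\lim_{t\to\infty}\E F_{f,1}(\xi_t)$ exists. For every $\eta>0$, there are $t_0$ and $g\ge0$ with $\|g\|_2\le\eta$ such that
\begin{equation}\label{fact}
\big|\nabla_xP_tF_{f,\phi}(S)-c_f\,(\tau_t*\phi)(x)\,\nabla_xh(S)\big|\le\eta+\sum_{y\in S}g(x-y)
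\end{equation}
for all $x$, $S$, $t\ge t_0$, and all $\phi$ with $|\phi|\le1$ and $\Lip\phi\le1/t_0$.
\end{lemma}

\noindent If $f$ is quasi-local and $|\phi|\le1$, then $|F_{f,\phi}-F_{f',\phi}|\le W_g$. By \eqref{energy}, $c_f$ still exists and $|c_f-c_{f'}|\le C\eta$. We shall use
\begin{align*}
f_1(S)&=\sum_yD(y)\nabla_yh(S),\\
f_2(S)&=\frac12\big(\nabla_0h(S\setminus0)\big)^2+\frac{\lambda_c}2\sum_yD(y)\big(\nabla_yh(S)\big)^2,\\
f_3(S)&=\nabla_0h(S_{<0}).
\end{align*}
These functions are quasi-local by Lemma \ref{lem:h}, with $f_i'(S)=f_i(S\cap Q_R)$. We have $F_{f_3,\phi}(S)=\mu_S(\phi)$, and $c_{f_3}=1/A$ because $\E h(\xi_t)=1$. The coefficients of \eqref{kpp} are $\sigma$, given by (H), and
\begin{equation}\label{ab}
a=Ac_{f_1}=\lim_{t\to\infty}\E\,\cJ h(\xi_t),\qquad b=Ac_{f_2}=\frac12\lim_{t\to\infty}\E\,\Gamma h(\xi_t).
\end{equation}
We check at the end of Appendix \ref{appA} that $0<b\le\lambda_ca$.

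\subsection{Main convergence results}

Let $\varphi\ge0$ be bounded and Lipschitz on $\R^d$. Let $v^\varphi$ be the bounded mild solution of \eqref{kpp} with initial value $\varphi$. We rescale the population as
\[
X^{n,S}_t=\frac1{An}\sum_{x\in\xi^S_{nt}}\delta_{x/\sqrt n}.
\]

\begin{theorem}\label{th:super}
Let $t>0$ and $M\ge1$, and let $n\to\infty$.\\
(i) Uniformly in $x\in\Z^d$,
\begin{align}
n\,\E^n\big[1-e^{-\langle X^{n,x}_t,\varphi\rangle}\big]&=v^\varphi_t(x/\sqrt n)+o(1),\label{laplace}\\
n\,\E^n\langle X^{n,x}_t,\varphi\rangle&=e^{at}p_t\varphi(x/\sqrt n)+o(1).\label{mean}
\end{align}
(ii) Uniformly over the sets $S$ with $1\le|S|\le Mn$,
\[
n\,\E^n\langle X^{n,S}_t,\varphi\rangle\ge h(S)\min_{x\in S}e^{at}p_t\varphi(x/\sqrt n)-o(|S|).
\]
\end{theorem}

\noindent The limit in \eqref{laplace} is the log-Laplace functional of the super-Brownian motion with growth rate $a$ and branching rate $2b$. By duality, the fluctuations of one family become the competition term for a spatially extended population.

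\begin{theorem}\label{th:kpp}
Let $(\zeta_t)$ be the contact process with parameter $\lambda_n$ in which the sites $x$ are initially occupied independently, with probabilities $\varphi(x/\sqrt n)/(An)$. Let $t>0$ and let $\psi$ be continuous with compact support. As $n\to\infty$,
\[
\sup_x\big|n\,\P^n(x\in\zeta_{nt})-v^\varphi_t(x/\sqrt n)\big|\to0,
\]
\[
n^{1-d/2}\sum_{x\in\zeta_{nt}}\psi(x/\sqrt n)\to\int_{\R^d}\psi(y)v^\varphi_t(y)\,dy\quad\text{in }L^2.
\]
\end{theorem}

\noindent The factor $A$ in the initial density accounts for the short initial period during which isolated individuals build up clusters. To prove these theorems, we first average the local configuration in the test functions, and then identify the drift and the bracket in the martingale problem.

\subsection{Averaging of the competition}

The following statement plays the role of the replacement lemma in the theory of hydrodynamic limits \cite{KL}.

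\begin{prop}\label{prop:repl}
Let $f$ be quasi-local and $T,M,\ell>0$. As $n\to\infty$,
\[
\E^n\big|F_{f,\phi}(\xi^S_t)-c_f\langle\xi^S_t,\phi\rangle\big|=o(|S|),
\]
uniformly over $1\le|S|\le Mn$, $n^{4/d}\le t\le nT$, $|\phi|\le1$ and $\Lip\phi\le\ell/\sqrt n$. For $t=nT$, this also holds uniformly over the indicators $\phi$ of cubes of side $2\sqrt n$.
\end{prop}

\begin{proof}
By \eqref{energy}, there is $C=C(T,M)$ such that
\begin{equation}\label{energy2}
\E^nW_g(\xi^S_s)\le C\|g\|_2|S|\qquad\text{for }\tfrac12n^{4/d}\le s\le nT.
\end{equation}
We may therefore assume that $f$ is local and, after subtracting a constant, that $c_f=0$. Let $F=F_{f,\phi}$. Fix $\eta>0$, and take $g$ and $m=t_0$ from Lemma \ref{lem:fact}. For large $n$, adding the points of $B\in\cS$ one at a time in \eqref{fact} gives $|P_mF(B)|\le\eta|B|+W_g(B)$. Together with \eqref{duhamel} and \eqref{var}, this yields
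\[
\E^n|F(\xi^B_m)|\le\eta|B|+W_g(B)+Cm|B|/n+C\sqrt{m|B|}.
\]
We take $B=\xi^S_{t-m}$. Since $\P^n(B\ne\emptyset)\le|S|\theta^n_{t-m}$, the Markov property and the Cauchy--Schwarz inequality give
\[
\E^n|F(\xi^S_t)|\le C|S|\Big(\eta+\frac mn+\sqrt{m\,\theta^n_{t-m}}\Big).
\]
For each fixed $s$ and large $n$ we have $\theta^n_{t-m}\le\theta^n_s$, and $\theta^n_s\to\theta_s$. Hence $\theta^n_{t-m}\to0$ uniformly, which proves the first claim.

The indicator of a cube of side $2\sqrt n$ agrees with an $\ell/\sqrt n$-Lipschitz function with values in $[0,1]$, except at $O(n^{d/2}/\ell)$ sites. Each site belongs to $\xi^S_{nT}$ with probability at most $C|S|n^{-d/2}$. Letting $\ell\to\infty$ proves the second claim.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{th:super}]
We treat the linear and nonlinear statements together. For $\beta\in\{0,1\}$, let $v$ solve
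\[
v_s=p_s\varphi+\int_0^sp_{s-r}\psi_r\,dr,\qquad \psi_r=av_r-\beta bv_r^2.
\]
Thus $v_s=e^{as}p_s\varphi$ if $\beta=0$, and $v=v^\varphi$ if $\beta=1$. On $[0,t]\times\R^d$, the function $v$ is nonnegative, bounded, uniformly continuous, and uniformly Lipschitz in space. All the estimates below are uniform over $1\le|S|\le Mn$.

\medskip\noindent\textbf{Step 1} We define the test functions
\[
U_s=\frac1{An}\Big(P_{ns}\langle\cdot,\varphi^{(n)}\rangle+\int_0^sP_{n(s-r)}\langle\cdot,\psi_r^{(n)}\rangle\,dr\Big),\qquad 0\le s\le t.
\]
They satisfy $U_0(\xi^S_{nt})=\langle X^{n,S}_t,\varphi\rangle$, $\|\nabla U_s\|\le C/n$, and
\begin{equation}\label{dU}
\partial_sU_s=n\cL U_s+\frac1{An}\langle\cdot,\psi^{(n)}_s\rangle.
\end{equation}
By (H), $A^{-1}\tau_{nr}*\psi^{(n)}-(p_r\psi)^{(n)}$ tends to $0$ uniformly in space, over $r$ in compact subsets of $(0,\infty)$, and over functions $\psi$ with a common bound and Lipschitz constant. We apply Lemma \ref{lem:fact} with $f=1$ to each term of $U_s$. The part $s-r\le\delta'$ of the integral contributes only $O(\delta')$ to $n\nabla_xU_s$. Consequently, for all $\eta,\delta>0$, there is $g\ge0$ with $\|g\|_2\le\eta$ such that, for large $n$, $s\in[\delta,t]$ and all $x$, $B$,
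\begin{equation}\label{gradU}
\big|n\nabla_xU_s(B)-v^{(n)}_s(x)\nabla_xh(B)\big|\le\eta+\sum_{y\in B}g(x-y).
\end{equation}
Adding the points of $B$ in lexicographical order, we deduce
\begin{equation}\label{valU}
\big|nU_s(B)-\mu_B(v^{(n)}_s)\big|\le\eta|B|+W_g(B).
\end{equation}

\medskip\noindent\textbf{Step 2} If $\beta=0$, let $\chi(y)=y$. If $\beta=1$, let $\chi\in C^3_b(\R)$ be equal to $1-e^{-y}$ on $[-1,\infty)$. We show that
\begin{equation}\label{mart}
\E^n\chi\big(\langle X^{n,S}_t,\varphi\rangle\big)=\chi(U_t(S))+o(|S|/n).
\end{equation}
In this step we abbreviate $\xi=\xi^S_{ns}$, $U=U_{t-s}$ and $\phi=v^{(n)}_{t-s}$, and functions on $\cS$ are evaluated at $\xi$. The accelerated process has generator $n\cL+\cJ$. We use the martingale problem and Taylor's formula. The terms $n\cL U$ cancel by \eqref{dU}, and we get $\E^n\chi(\langle X^{n,S}_t,\varphi\rangle)-\chi(U_t(S))=\int_0^t\E^n\mathcal R_s\,ds$ with
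\[
\mathcal R_s=\chi'(U)\Big(\cJ U-\frac1{An}\langle\xi,a\phi-\beta b\phi^2\rangle\Big)+\frac n2\chi''(U)\,\Gamma U+O(|\xi|/n^2).
\]
Since $|\mathcal R_s|\le C|\xi|/n$, it is enough to show that $\E^n\mathcal R_s=o(|S|/n)$ uniformly for $s\in[\delta,t-\delta]$.

By \eqref{gradU} and \eqref{energy2}, the differences $n\cJ U-F_{f_1,\phi}$ and $\frac{n^2}2\Gamma U-F_{f_2,\phi^2}$ are $o(|S|)$ in $L^1$. Here we have used that $D$ has finite range, so that $\phi$ varies by $O(n^{-1/2})$ along an arrow. Proposition \ref{prop:repl} replaces these two test functions by $\frac aA\langle\xi,\phi\rangle$ and $\frac bA\langle\xi,\phi^2\rangle$. Therefore
\[
\E^n\mathcal R_s=\frac b{An}\E^n\big[(\beta\chi'+\chi'')(U)\,\langle\xi,\phi^2\rangle\big]+o(|S|/n).
\]
The function $\beta\chi'+\chi''$ is bounded and vanishes on $[-1,\infty)$. Since $v\ge0$, \eqref{valU} and \eqref{energy2} give $\P^n(U<-1)=o(|S|/n)$. By \eqref{var}, $\E^n|\xi|^2\le Cn|S|$. The Cauchy--Schwarz inequality then gives $\E^n[|\xi|\ind_{U<-1}]=o(|S|)$, and \eqref{mart} is proved.

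\medskip\noindent\textbf{Step 3} Taking $B=\emptyset$ in \eqref{gradU} shows that $nU_t(\{x\})-v^{(n)}_t(x)\to0$ uniformly. With \eqref{mart}, this proves (i).

For (ii), take $\beta=0$ and $m=n^{4/d}=o(n)$. By the definition of $U$, then \eqref{valU} and \eqref{energy} at criticality,
\[
nU_t(S)=nP_mU_{t-m/n}(S)+o(|S|)=\E\,\mu_{\xi^S_m}(v^{(n)}_t)+o(|S|).
\]
The measure $\E\mu_{\xi^S_m}$ has mass $P_mh(S)=h(S)$, and it is dominated by $\sum_{x\in S}\tau_m(\cdot-x)$. The integral of $\dist(\cdot,S)$ against it is thus at most $C|S|\sqrt m$. Hence
\[
\E\,\mu_{\xi^S_m}(v^{(n)}_t)\ge h(S)\min_Sv^{(n)}_t-C|S|\sqrt{m/n},
\]
and (ii) follows from \eqref{mart}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kpp}]
By duality,
\[
\P^n(x\in\zeta_{nt})=\E^n\Big[1-\prod_{y\in\xi^x_{nt}}\Big(1-\frac{\varphi^{(n)}(y)}{An}\Big)\Big].
\]
The product differs from $e^{-\langle X^{n,x}_t,\varphi\rangle}$ by at most $C|\xi^x_{nt}|/n^2$. So \eqref{laplace} gives the first claim, and the convergence of the mean in the second.

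For the variance, let $F=\langle\cdot,\psi^{(n)}\rangle$. We may restrict $\zeta_0$ to a finite box and let the box grow afterwards, since the bounds will not depend on it. For $s\le nt$ we have $\P^n(x\in\zeta_s)\le C/n$, and $|\nabla_xP^n_sF|\le\tau^n_s*|\psi^{(n)}|(x)$. The squared $\ell^2$ norm of the latter function is at most $Cn^{d/2}$. By \eqref{cov}, the mean of the conditional variance of $F(\zeta_{nt})$ given $\zeta_0$ is at most $Cn^{d/2}$. By the Efron--Stein inequality, the variance of $P^n_{nt}F(\zeta_0)$ is at most $Cn^{d/2-1}$. Thus the variance of $n^{1-d/2}F(\zeta_{nt})$ is $O(n^{2-d/2})$, which tends to $0$.
\end{proof}

\section{Survival and spread of the population}

We now turn to the behaviour over an infinite time horizon. Let $d_H$ be the Hausdorff distance, and let $\mathbb B(r)$ be the closed Euclidean ball of radius $r$ centred at the origin. Recall that $c_*=\sigma\sqrt{2a}$.

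\begin{theorem}\label{th:surv}
For every $t>0$,
\begin{equation}\label{survt}
\lim_{n\to\infty}n\,\theta^n_{nt}=\bar v_t:=\frac{a}{b(1-e^{-at})}.
\end{equation}
Moreover $\theta(\lambda)\sim\dfrac ab\,(\lambda-\lambda_c)$ as $\lambda\downarrow\lambda_c$.
\end{theorem}

\begin{theorem}\label{th:shape}
For every $\delta>0$ there is $\varepsilon_0>0$ such that, for $0<\lambda-\lambda_c<\varepsilon_0$, almost surely on survival,
\[
\limsup_{t\to\infty}\ d_H\Big(\frac{\xi_t}{t\sqrt{\lambda-\lambda_c}},\ \mathbb B(c_*)\Big)\le\delta.
\]
\end{theorem}

\noindent The same bound follows at once for the set $\bigcup_{s\le t}\xi_s$, which is the one that appears in the classical shape theorem. That theorem is not used in the proof.

\subsection{Survival up to a finite horizon}

\begin{proof}[Proof of \eqref{survt}]
For a constant initial value $z$, the solution $v^z_t$ of the logistic equation increases to $\bar v_t$ as $z\to\infty$. So \eqref{laplace} gives $\liminf n\theta^n_{nt}\ge\bar v_t$.

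For the upper bound, we first show that
\begin{equation}\label{apriori}
m\,\theta^n_m\le C\qquad\text{for }m\le n,
\end{equation}
by an induction on scales of the kind used in \cite{HH}. By additivity,
\[
\theta^n_{2m}\le\P^n(|\xi_m|>\eta m)+\theta^n_m\,\E^n\big[|\xi_m|\ind_{|\xi_m|\le\eta m}\big].
\]
We have $y\le2(1-e^{-y})$ on $[0,1]$, and $\lambda_n\le\lambda_m$. So the last expectation is at most $2\eta m\,\E^m[1-e^{-|\xi_m|/(\eta m)}]$. By \eqref{laplace}, this is at most $4\eta\bar v_1$ for $m\ge m_0(\eta)$. We choose $\eta=1/(16\bar v_1)$ and obtain $2m\theta^n_{2m}\le C+\frac12m\theta^n_m$ for $m_0\le m\le n$. This implies \eqref{apriori}.

Now let $0<\delta<t\wedge1$. By \eqref{apriori}, $\theta^n_{nt}\le\E^n[1\wedge Y]$ with $Y=C|\xi_{n(t-\delta)}|/(\delta n)$. Since $1\wedge Y\le(1-e^{-zY})/(1-e^{-z})$ for all $z>0$, \eqref{laplace} gives
\[
\limsup_{n\to\infty}n\theta^n_{nt}\le\frac{\bar v_{t-\delta}}{1-e^{-z}}.
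\]
We let $z\to\infty$ and $\delta\to0$.
\end{proof}

\subsection{Families travelling at a prescribed velocity}

For $y\in\R^d$, let $\Lambda(y)=\Z^d\cap\sqrt n\,(y+[-1,1]^d)$. Given $M\ge1$, a \textit{seed at $y$} is a set $B\subset\Lambda(y)$ such that
\[
h(B)\ge Mn\qquad\text{and}\qquad|B|\le3AMn.
\]
Seeds are detected by the function $\Psi(S)=h(S)-|S|/(2A)$, which satisfies $\|\nabla\Psi\|\le1$:
\begin{equation}\label{seed}
\text{if }S\subset\Lambda(y)\text{ and }\Psi(S)\ge Mn,\text{ then }S\text{ contains a seed at }y.
\end{equation}
Indeed, let $k=\lceil2AMn\rceil$. If $|S|\le k$, then $S$ is a seed. Otherwise, let $B$ consist of the $k$ points with the largest $\mu_S$-weights. By \eqref{mu}, $h(B)\ge kh(S)/|S|\ge k/(2A)\ge Mn$.

Moreover $h(S\cap\Lambda(y))\ge\mu_S(\Lambda(y))$. So Proposition \ref{prop:repl} with $f=f_3$ shows that, for fixed $T$ and $M$,
\begin{equation}\label{Psi}
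\Psi\big(\xi^B_{nT}\cap\Lambda(y)\big)\ge\frac{|\xi^B_{nT}\cap\Lambda(y)|}{2A}-\mathcal E,\qquad \mathcal E\ge0,\quad \E^n\mathcal E=o(|B|),
\end{equation}
uniformly in $y$ and in $1\le|B|\le3AMn$. We fix a nonzero Lipschitz function $\varphi_0$ with values in $[0,1]$ and support in $[-\frac12,\frac12]^d$.

\begin{prop}\label{prop:block}
Let $|u|<c_*$ and $\delta\in(0,1)$. There are $M$ and $n_0$ such that, for $n\ge n_0$ and every seed $B$ at $0$,
\[
\P^n\Big(\xi^B\text{ survives and }\limsup_{t\to\infty}\dist\big(u,\sqrt n\,\xi^B_t/t\big)\le\delta\Big)\ge1-\delta.
\]
\end{prop}

\begin{proof}
\textbf{Step 1} Let $e_1$ be the first basis vector. Since $a>|u|^2/(2\sigma^2)$, we can choose $T\ge1/\delta$ such that, for both signs,
\[
e^{aT}p_T\varphi_0(x-uT\mp e_1)\ge5\qquad\text{for all }x\in[-2,2]^d.
\]
Let $B$ be a seed at $y$, and let $\Lambda^\pm=\Lambda(y+uT\pm e_1)$. After a lattice translation, we may assume that $|y|_\infty\le n^{-1/2}$. Theorem \ref{th:super} (ii) with $\varphi=\varphi_0(\cdot-uT\mp e_1)$ gives $\E^n|\xi^B_{nT}\cap\Lambda^\pm|\ge5AMn-o(n)$. By \eqref{Psi},
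\[
\E^n\Psi(\xi^B_{nT}\cap\Lambda^\pm)\ge\tfrac52Mn-o(n).
\]
Let $\tilde\xi^B$ be the process confined to the ball of centre $\sqrt n\,y$ and radius $R\sqrt n$. By Lemma \ref{lem:conf}, we can choose an integer $R$, independently of $M$, such that for large $n$
\[
\E^n|\xi^B_{nT}\setminus\tilde\xi^B_{nT}|\le|B|\,q^n_{nT}\big((R-\sqrt d)\sqrt n\big)\le Mn/4.
\]
For $n\ge n_0(M)$, the variable $\Psi(\tilde\xi^B_{nT}\cap\Lambda^\pm)$ then has mean at least $2Mn$. By \eqref{var}, its variance is at most $CMn^2$, with $C$ independent of $M$. Chebyshev's inequality and \eqref{seed} give
\begin{equation}\label{onestep}
\P^n\big(\tilde\xi^B_{nT}\text{ contains seeds at }y+uT+e_1\text{ and at }y+uT-e_1\big)\ge1-C/M.
\end{equation}

\noindent\textbf{Step 2} We compare with oriented percolation on the sites $(i,j)\in\Z\times\Z_+$ with $i+j$ even, where $(i,j)$ points to $(i\pm1,j+1)$. Let $y_{ij}=juT+ie_1$. The site $(0,0)$ is declared active, with seed $B$.

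Suppose that $(i,j)$ is active, with an $\cF_{jnT}$-measurable seed at $y_{ij}$ contained in $\xi^B_{jnT}$. We call it open if the event in \eqref{onestep} occurs for this seed during $[jnT,(j+1)nT]$. In that case both sites $(i\pm1,j+1)$ become active, and their seeds are chosen by a fixed rule among those produced. Inactive sites are called open.

Given $\cF_{jnT}$, the states of sites of level $j$ at mutual distances greater than $2R$ are independent, because they depend on disjoint balls. By successive conditioning, any $k$ sites at mutual $\ell^\infty$-distances greater than $2R$ are all closed with probability at most $(C/M)^k$. Under this condition, and for fixed $R$, the probability of an infinite open oriented path from $(0,0)$ tends to $1$ as $C/M\to0$ (Durrett \cite[Theorem 4.1]{Dur}). We choose $M$ so that it exceeds $1-\delta$.

All the sites of such a path are active and satisfy $|i|\le j$. For $t\in[jnT,(j+1)nT]$, the set $\xi^B_t$ therefore has a point within distance $(j+R)\sqrt n$ of $\sqrt n\,juT$. The upper limit in the statement is then at most $1/T\le\delta$.
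\end{proof}

\subsection{Survival forever}

\begin{lemma}\label{lem:start}
For all $M\ge1$ and $\eta>0$, there is $t>0$ such that
\[
\liminf_{n\to\infty}n\,\P^n(\xi_{nt}\text{ contains a seed at }0)\ge a/b-\eta.
\]
\end{lemma}

\begin{proof}
Let $Y=\langle X^{n,0}_t,\varphi_0\rangle$. By \eqref{Psi} and \eqref{seed}, there is a seed as soon as $Y\ge4M$ and $\mathcal E\le Mn$. We have $\P^n(\mathcal E>Mn)=o(1/n)$. For $z>0$,
\[
\ind_{Y\ge4M}\ge1-e^{-zY}-4Mz\ind_{\xi_{nt}\ne\emptyset}.
\]
By \eqref{laplace} and \eqref{survt}, the lower limit is at least $v^{z\varphi_0}_t(0)-4Mz\bar v_t$. Every solution of \eqref{kpp} whose initial value is continuous, not identically zero, and between $0$ and $a/b$, converges locally uniformly to $a/b$ (Aronson and Weinberger \cite{AW}). It remains to choose $z$ small and then $t$ large.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:surv}]
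We have $\theta(\lambda_n)\le\theta^n_{nt}$ for all $t$, so \eqref{survt} gives $\limsup n\theta(\lambda_n)\le a/b$. Proposition \ref{prop:block} with $u=0$, Lemma \ref{lem:start} and the Markov property give $\liminf n\theta(\lambda_n)\ge(1-\delta)(a/b-\eta)$ for all small $\delta,\eta>0$.
\end{proof}

\subsection{The asymptotic shape}

\begin{proof}[Proof of Theorem \ref{th:shape}]
\textbf{Step 1} Let $|u|<c_*$, and let $E_u$ be the event of Proposition \ref{prop:block} for the process started from the origin. By that proposition and Lemma \ref{lem:start}, $\P^n(E_u)>0$ for all large $n$. The property defining $E_u$ is increasing, and is not affected by a fixed shift in space or time. Hence
\[
\P^n(E_u\,|\,\cF_s)\ge\P^n(E_u)\ind_{\xi_s\ne\emptyset}.
\]
By L\'evy's zero-one law, $E_u$ holds almost surely on survival. We apply this to a finite subset of the open ball that is $\delta$-dense in $\mathbb B(c_*)$. For large $n$, almost surely on survival, every point of $\mathbb B(c_*)$ is then within $3\delta$ of $\sqrt n\,\xi_t/t$ for all large $t$.

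\medskip\noindent\textbf{Step 2} Let $e$ be a unit vector and $k=c_*e/\sigma^2$, so that $\sigma^2|k|^2/2=a$ and $|k|c_*=2a$. The function
\[
\mathcal M_t=\sum_x\tau^n_t(x)\exp(k\cdot x/\sqrt n)
\]
is submultiplicative. Choose $T$ such that $2A\le\exp(a\delta T)$. By \eqref{mean} and the uniform integrability provided by Lemma \ref{lem:tau}, $\mathcal M_{nT}\to A\exp(2aT)$. For large $n$, we thus have $\mathcal M_t\le C\exp((2+\delta)at/n)$ for all $t$. By Markov's inequality, for integers $j\ge1$,
\[
\P^n\big(\exists x\in\xi_j:\ x\cdot e>(1+\delta)c_*(j-1)/\sqrt n\big)\le C\exp(-a\delta j/n).
\]
If such a site is occupied at some time in $[j-1,j]$, then by the strong Markov property it is still occupied at time $j$ with probability at least $\exp(-1)$. The Borel--Cantelli lemma shows that, almost surely, $\sqrt n\,\xi_t/t\subset\{y:\ y\cdot e\le(1+\delta)c_*\}$ for all large $t$. Using finitely many directions $e$, we get $\sqrt n\,\xi_t/t\subset\mathbb B((1+2\delta)c_*)$ for all large $t$. Since $\delta$ is arbitrary and $\lambda-\lambda_c=1/n$, the theorem follows.
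\end{proof}

\appendix

\section{Properties of the test functions}\label{appA}

In this appendix $\lambda=\lambda_c$. By additivity and telescoping,
\[
|\nabla_x\nabla_yP_tF|\le\E\sum_{z\in\xi^x_t,\ z'\in\xi^y_t}\sup|\nabla_z\nabla_{z'}F|.
\]
If $f$ is local and $|\phi|\le1$, then $\nabla_z\nabla_{z'}F_{f,\phi}$ is bounded, and it vanishes when $|z-z'|$ exceeds a constant depending on $f$. Proposition \ref{prop:mom} (iv) gives
\begin{equation}\label{second}
|\nabla_x\nabla_yP_tF_{f,\phi}|\le C_fG(x-y)\qquad\text{for all }t\ge0.
\end{equation}

Let us provisionally define $h$ as a pointwise limit of $(At)^{-1}\int_0^t\E|\xi^S_s|\,ds$ along a sequence $t\to\infty$. This function has all the properties listed in Lemma \ref{lem:h}. Indeed, $\nabla_x\E|\xi^S_t|=\E|\xi^x_t\setminus\xi^S_t|$ gives the properties of the first differences, \eqref{second} bounds the second differences, and $P_sh=h$ by dominated convergence. The existence of the full limit is obtained below.

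We need two more facts. First, apply the Cauchy--Schwarz inequality to $\sum_{x\in S}\ind_{z\in\xi^x_t}$, summed over $z$ and integrated. With Proposition \ref{prop:mom} (iv), it gives $(|S|\,\|\tau_t\|_1)^2\le C\,\E|\xi^S_t|\,W_G(S)$. Hence
\begin{equation}\label{cap}
|S|^2\le C\,h(S)\,W_G(S).
\end{equation}
Secondly, call $x\in S$ \textit{$\delta$-isolated} if $\sum_{y\in S\setminus x}G(x-y)\le\delta$, and let $I_\delta(S)$ be the number of such points. For them $|\nabla_xh(S\setminus x)-1|\le C\delta$. We always take $\delta$ small enough for this to imply $\nabla_xh(S\setminus x)\ge1/2$. Then $I_\delta\le2h$ by \eqref{mu}.

\begin{lemma}\label{lem:iso}
For every $R$ there is $c_R>0$ such that, for all $B\in\cS$,
\[
\E I_\delta(\xi^B_1)\ge c_R\big(|B|-\delta^{-1}W_{G_R*\tau_1}(B)\big).
\]
\end{lemma}

\begin{proof}
For $x\in B$, consider the event that during $[0,1]$ no arrow starts or ends in $x+Q_R$, and $x$ is the only site of this cube without a death mark. Let $c_R>0$ be its probability. On this event $\xi^B_1=\{x\}\cup\xi'_1$, where $\xi'$ is the process confined to the complement of the cube. The process $\xi'$ is independent of the event, and
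\[
\E\sum_{y\in\xi'_1}G(x-y)\le\sum_{x'\in B}G_R*\tau_1(x-x').
\]
We apply Markov's inequality and sum over $x$.
\end{proof}

We can now prove the Liouville property. The idea is that the ratio of two conserved quantities is a convergent martingale for the size-biased process. The latter is the analogue of the incipient infinite cluster of \cite{HHS}, and has about $t$ individuals at time $t$. Unless the ratio agrees with its value for one individual, the deaths of isolated individuals give it a quadratic variation of order $\int dt/t=\infty$.

\begin{prop}\label{prop:liouville}
Let $(w_t)_{t\ge0}$ be translation invariant functions on $\cS$ such that $w_t(\emptyset)=0$, $|\nabla_x\nabla_yw_t|\le CG(x-y)$ and $w_t=P_sw_{t+s}$ for all $s,t\ge0$. Then $w_0(S)=h(S)\,w_0(\{0\})$ for all $S$.
\end{prop}

\begin{proof}
\textbf{Step 1} Fix $S\ne\emptyset$. In this proof $\xi$ starts from $S$, and constants may depend on $S$. Let $\hat\P$ be the law of the Doob transform of $\xi$ by $h$. It has density $h(\xi_t)/h(S)$ on $\sigma(\xi_s,\ s\le t)$. Under $\hat\P$, the process $Z_t=w_t(\xi_t)/h(\xi_t)$ is a martingale. The hypothesis with $x=y$ gives $|w_t(B)|\le C|B|$. By \eqref{cap} and \eqref{energy},
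\[
\hat\E Z_t^2\le C\,\E W_G(\xi_t)\le C.
\]
So $Z_t$ converges in $L^2(\hat\P)$ to a limit $Z_\infty$, and the sum of its squared jumps has finite mean. We also have $\hat\E h(\xi_t)\le Ct$ for $t\ge1$ by \eqref{var}, and $\hat\P(|\xi_t|=1)\le|S|\theta_t\to0$.

In a state $B$ with $|B|\ge2$, the individual $x$ dies at rate $h(B\setminus x)/h(B)$. This makes $Z$ jump by $-(\nabla_xw_t-Z\nabla_xh)(B\setminus x)/h(B\setminus x)$. Since $h(B\setminus x)\le h(B)$, we get $\int_0^\infty V_S(t)\,dt<\infty$, where
\[
V_S(t)=\hat\E\Big[\frac{\ind_{|\xi_t|\ge2}}{h(\xi_t)^2}\sum_{x\in\xi_t}\big(\nabla_xw_t-Z_t\nabla_xh\big)^2(\xi_t\setminus x)\Big].
\]
We can thus choose $t_k\to\infty$ such that $t_k(V_S+V_{\{0\}})(t_k)\to0$ and $w_{t_k}(\{0\})$ converges to some $c$.

\medskip\noindent\textbf{Step 2} We claim that $Z_\infty=c$, $\hat\P$-almost surely. If not, there is $\eta\in(0,1)$ such that the event $\Omega'=\{2\eta<|Z_\infty-c|<1/\eta\}$ has probability $p>0$. If $x$ is $\delta$-isolated in $\xi_t$, then
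\[
\big|(\nabla_xw_t-Z_t\nabla_xh)(\xi_t\setminus x)-(w_t(\{0\})-Z_t)\big|\le C\delta(1+|Z_t|).
\]
We fix $\delta$ small enough. For large $k$, on $\Omega'\cap\{|Z_{t_k}-Z_\infty|\le\eta/2\}$, each $\delta$-isolated point then contributes at least $\eta^2$ to the sum in $V_S(t_k)$. Let $Y_k=I_\delta(\xi_{t_k})/h(\xi_{t_k})\le2$. Restricting to $\{h(\xi_{t_k})\le Nt_k\}$, we obtain for every $N>0$
\begin{equation}\label{Vlow}
t_kV_S(t_k)\ge\frac{\eta^2}N\Big(\hat\E[Y_k\ind_{\Omega'}]-\frac CN-o(1)\Big).
\end{equation}
Choose events $\Omega_k\in\sigma(\xi_s,\ s\le t_k-1)$ with $\hat\P(\Omega_k\triangle\Omega')\to0$. By Lemma \ref{lem:iso}, the bound $|B|\ge h(B)$ and \eqref{energy},
\[
\hat\E[Y_k\ind_{\Omega_k}]=\frac{\E[I_\delta(\xi_{t_k})\ind_{\Omega_k}]}{h(S)}\ge c_R\big(\hat\P(\Omega_k)-C\delta^{-1}\|G_R\|_2\big).
\]
For a large fixed $R$, this gives $\liminf_k\hat\E[Y_k\ind_{\Omega'}]\ge c_Rp/2$. For large $N$, \eqref{Vlow} then contradicts $t_kV_S(t_k)\to0$. The claim is proved.

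It follows that $w_0(S)/h(S)=\hat\E Z_\infty=c$. The same argument for the initial set $\{0\}$, with the same sequence $(t_k)$, gives $w_0(\{0\})=c$.
\end{proof}

\begin{proof}[Proof of Lemmas \ref{lem:h} and \ref{lem:fact}]
Let $f$ be local, $t_j\to\infty$, $|\phi_j|\le1$ and $\Lip\phi_j\to0$. The functions $w^j_s=P_{t_j-s}F_{f,\phi_j}$ satisfy \eqref{second}, and $|w^j_s(S)|+|\partial_sw^j_s(S)|\le C|S|$. Moreover
\[
|w^j_s(S+z)-w^j_s(S)|\le C|S|\,|z|\Lip\phi_j.
\]
By the Arzel\`a--Ascoli theorem and dominated convergence, every subsequence has a further subsequence whose limit satisfies the hypotheses of Proposition \ref{prop:liouville}. Hence, for each $S$,
\begin{equation}\label{oneside}
P_{t_j}F_{f,\phi_j}(S)-h(S)\,P_{t_j}F_{f,\phi_j}(\{0\})\to0.
\end{equation}
The case $f=1$, $\phi_j=1$ completes the proof of Lemma \ref{lem:h}.

The local function $\ind_{0\in S}f(S)$ vanishes at $\emptyset$, so it is a finite linear combination $\sum_B\alpha_B\ind_{S\cap B\ne\emptyset}$. Let $\check\phi(x)=\phi(-x)$. By duality,
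\[
P_tF_{f,\phi}(\{0\})=\sum_B\alpha_B\sum_x\phi(x)\P\big(\xi_t\cap(x+B)\ne\emptyset\big)=\sum_B\alpha_B\,\E\langle\xi^B_t,\check\phi\rangle.
\]
We apply \eqref{oneside} with $f=1$ to each term on the right. With $c_f=\sum_B\alpha_Bh(B)$, we obtain for each $S$
\begin{equation}\label{twoside}
P_{t_j}F_{f,\phi_j}(S)-c_f\,h(S)\,(\tau_{t_j}*\phi_j)(0)\to0.
\end{equation}
Taking $S=\{0\}$ and $\phi_j=1$ identifies $c_f$ with the limit in Lemma \ref{lem:fact}.

By translation, it suffices to prove \eqref{fact} for $x=0$. By \eqref{second}, replacing $S$ with $S\cap Q_R$ changes the left-hand side by at most $C\sum_{y\in S}G_R(y)$. We take $g=CG_R$ with $R$ large. There are finitely many subsets of $Q_R$, so \eqref{twoside} provides $t_0$.
\end{proof}

Finally, let us check that $0<b\le\lambda_ca$. We have $\Gamma h\ge I_\delta/4$. Lemma \ref{lem:iso} and \eqref{energy} give $8b\ge c_R(A-C\delta^{-1}\|G_R\|_2)$, which is positive for large $R$. The identity $\cL h=0$ reads $\sum_{x\in S}\nabla_xh(S\setminus x)=\lambda_c\cJ h(S)$. Since $0\le\nabla_xh\le1$, it implies $\Gamma h\le2\lambda_c\cJ h$, and so $b\le\lambda_ca$.

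\section{Technical result on the two-point function}\label{appB}

\begin{proof}[Proof of Lemma \ref{lem:tau}]
We start with $n=\infty$. Counting chains of arrows gives
\begin{equation}\label{brw}
\tau_t\le\sum_{j\ge0}\frac{(\lambda_ct)^j}{j!}D^{*j},
\end{equation}
which settles bounded times. Let $K=\sup_t\|\tau_t\|_1\in[1,\infty)$ and $N_t=\sum_x\tau_t(x)e^{|x|/(R\sqrt t)}$. We use $\tau_{4t}\le\tau_t^{*4}$, split the sum at $|x|=R\sqrt t$, and apply the Cauchy--Schwarz inequality and the second moment bound in (H). For $t\ge1$, this gives
\[
N_{4t}\le\Big(\sum_x\tau_t(x)e^{|x|/(2R\sqrt t)}\Big)^4\le\Big(2K+\frac{\sqrt{CN_t}}R\Big)^4.
\]
For large $R$, the bound $N_t\le(3K)^4$ holds on $[1,4]$ by \eqref{brw}, and passes from $t$ to $4t$. So it holds for all $t\ge1$. Given $\kappa$, fix an integer $j\ge(\kappa R)^2$. For $t\ge j$,
\[
\sum_x\tau_t(x)e^{\kappa|x|/\sqrt t}\le N_{t/j}^{\,j}\le(3K)^{4j}.
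\]
This proves the first estimate at criticality. The second one is part of (H).

For finite $n$, \eqref{duhamel} and additivity give
\[
\tau^n_s\le\tau_s+\frac1n\int_0^s\tau^n_r*D*\tau_{s-r}\,dr.
\]
Fix $t\le nT$. The $\ell^1$ norm with weight $e^{\kappa|x|/\sqrt{1+t}}$ is submultiplicative under convolution, and the norms of $D$ and of $\tau_s$, $s\le t$, are bounded uniformly in $t$. Gronwall's lemma on $[0,t]$ gives the first estimate. For the second, we put the supremum norm on $\tau_{s-r}$ when $r\le s/2$, and on $\tau^n_r$ otherwise. The function $y(s)=(1+s)^{d/2}\|\tau^n_s\|_\infty$ then satisfies $y(s)\le C+\frac Cn\int_0^sy(r)\,dr$ on $[0,nT]$, and Gronwall's lemma applies again.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AW} D.G. Aronson and H.F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \textit{Adv. Math.} 30 (1978), 33--76.

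\bibitem{BW} D.J. Barsky and C.C. Wu. Critical exponents for the contact process under the triangle condition. \textit{J. Stat. Phys.} 91 (1998), 95--124.

\bibitem{BG} C. Bezuidenhout and G. Grimmett. The critical contact process dies out. \textit{Ann. Probab.} 18 (1990), 1462--1482.

\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387 (2026).

\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Convergence of $k$-point functions in high dimensional percolation. arXiv:2604.08462 (2026).

\bibitem{DFL} A. De Masi, P.A. Ferrari and J.L. Lebowitz. Reaction-diffusion equations for interacting particle systems. \textit{J. Stat. Phys.} 44 (1986), 589--644.

\bibitem{Dur} R. Durrett. Ten lectures on particle systems. In \textit{Lectures on Probability Theory (Saint-Flour 1993)}, Lecture Notes in Math. 1608, 97--201. Springer, 1995.

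\bibitem{DG} R. Durrett and D. Griffeath. Contact processes in several dimensions. \textit{Z. Wahrsch. Verw. Gebiete} 59 (1982), 535--552.

\bibitem{DN} R. Durrett and C. Neuhauser. Particle systems and reaction-diffusion equations. \textit{Ann. Probab.} 22 (1994), 289--333.

\bibitem{DP} R. Durrett and E.A. Perkins. Rescaled contact processes converge to super-Brownian motion in two or more dimensions. \textit{Probab. Theory Related Fields} 114 (1999), 309--399.

\bibitem{Hin} H. Hinrichsen. Non-equilibrium critical phenomena and phase transitions into absorbing states. \textit{Adv. Phys.} 49 (2000), 815--958.

\bibitem{HHS} R. van der Hofstad, F. den Hollander and G. Slade. Construction of the incipient infinite cluster for spread-out oriented percolation above $4+1$ dimensions. \textit{Comm. Math. Phys.} 231 (2002), 435--461.

\bibitem{HH} R. van der Hofstad and M. Holmes. The survival probability and $r$-point functions in high dimensions. \textit{Ann. of Math.} 178 (2013), 665--685.

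\bibitem{HS04} R. van der Hofstad and A. Sakai. Gaussian scaling for the critical spread-out contact process above the upper critical dimension. \textit{Electron. J. Probab.} 9 (2004), 710--769.

\bibitem{HS10} R. van der Hofstad and A. Sakai. Convergence of the critical finite-range contact process to super-Brownian motion above the upper critical dimension: the higher-point functions. \textit{Electron. J. Probab.} 15 (2010), 801--894.

\bibitem{KL} C. Kipnis and C. Landim. \textit{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{Lig} T.M. Liggett. \textit{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.

\bibitem{MT} S. M\'el\'eard and V.C. Tran. Nonlinear historical superprocess approximations for population models with past dependence. \textit{Electron. J. Probab.} 17 (2012), no. 47.

\bibitem{Sak} A. Sakai. Mean-field critical behavior for the contact process. \textit{J. Stat. Phys.} 104 (2001), 111--143.

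\end{thebibliography}
}

\end{document}
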